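\documentclass[12pt,reqno]{amsart}
\usepackage{a4wide,amssymb}
\numberwithin{equation}{section}
\newtheorem{thrm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\diag}{diag}
\newcommand{\CX}{\mathbb{C}}
\newcommand{\RE}{\mathbb{R}}
\newcommand{\ZE}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\we}{\wedge}
\newcommand{\minus}{\smallsetminus}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\omf}{\omega_{\mathrm{fl}}}
\newcommand{\eps}{\varepsilon}
\let\phi=\varphi

\begin{document}

\title[Coassociative tori over cone manifolds]{Coassociative tori and compact $G_2$-manifolds over Euclidean cone manifolds}
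\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct compact $G_2$-manifolds from flat 4-torus bundles over Euclidean cone 3-manifolds by inserting ALG gravitational instantons along the singular link. The cone manifold need not be an orbifold. The $G_2$-metrics collapse to it along a torus fibration, and every fibre, smooth or singular, is calibrated outside an arbitrarily thin neighbourhood of the critical set. This set has codimension four when all the cone angles exceed $\pi$. The figure-eight knot gives an example of the latter kind, with holonomy $G_2$ and with $b^2=1$, $b^3=2$. We do not show that the fibres can be made calibrated near the critical set.
\end{abstract}

\maketitle

\section*{Introduction}

When the fibres of an isotrivial elliptic K3 surface are shrunk, its Ricci-flat metrics converge to a 2-sphere which is flat away from finitely many cone points. For a Kummer surface the limit is an orbifold, but other limits occur, such as the surface of a regular icosahedron. Chen, Viaclovsky and Zhang~\cite{CVZ}, extending work of Gross and Wilson~\cite{GW}, recovered the collapsing metrics by gluing in one of Hein's ALG spaces~\cite{hein} at each cone point. This paper develops a seven-dimensional counterpart, in which the sphere is replaced by a Euclidean cone 3-manifold and the elliptic curves by coassociative 4-tori.

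Coassociative submanifolds were introduced by Harvey and Lawson~\cite{HL}. By McLean's theorem~\cite{mclean}, a coassociative K3 surface or 4-torus moves in a 3-dimensional family, so either may be the fibre of a map from a $G_2$-manifold to a 3-manifold. On a compact manifold with holonomy $G_2$ such a map must have singular fibres~\cite{bar}. Kovalev~\cite{kov} proposed a construction of K3 fibrations on twisted connected sums, which was completed by Englebert~\cite{eng}, and Donaldson~\cite{don} has described their expected collapsed limits. Torus fibrations, which underlie the mirror symmetry conjectures of~\cite{ach,GYZ}, are less well understood. Goldstein~\cite{gol} found one on a Joyce manifold, but only for a closed $G_2$-structure with small torsion. Its singularities are not isolated, and the problem of passing to the torsion-free structure is left open in~\cite[\S3]{kov}.

We have three results. The first is a construction of compact $G_2$-manifolds. Its input is a flat 4-torus bundle over the complement of a link in a Euclidean cone manifold, satisfying two algebraic conditions (Definition~\ref{adm}), and there are no further obstructions. When the cone manifold is an orbifold we get resolutions of flat 7-orbifolds, as in Joyce's construction~\cite{joyce}. The cone angles $4\pi/3$, $3\pi/2$ and $5\pi/3$ are also allowed. There is then no flat orbifold to resolve, and the singular fibres are reduced.

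The second result concerns the torsion-free structure itself. We deform the torus fibration so that all its fibres are calibrated outside any prescribed neighbourhood of its critical \emph{points}. For the three angles just listed, these points form a 3-dimensional submanifold.

The third is an example. Every cover of $S^3$ branched along the figure-eight knot with indices at most~3 provides input for the construction. The double cover gives a manifold with holonomy $G_2$, fundamental group $\ZE_5$ and $(b^2,b^3)=(1,2)$, whose singular fibres are parameterized by a knot.

This falls short of a fibration which is calibrated everywhere. Whether a smooth compact manifold with holonomy $G_2$ has such a torus fibration is not settled here; see the remarks in~\S\ref{main}.

Several ingredients are borrowed. Gluing families of hyper-K\"ahler 4-manifolds along 3-manifolds is the method of~\cite{joyce,JK}, where ALE spaces are used, and the final correction of the 3-form uses Joyce's equation. The ALG metrics are due to Hein~\cite{hein} and, for the orbifold angles, also to Biquard and Minerbe~\cite{BM}. We rederive them from the Tian--Yau theorem because we need symmetry and exponential decay; related results on fast decay were proved by Wang~\cite{wang}.

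After some background in~\S\ref{back}, we build the approximate structures in~\S\ref{approx} and state the Main Theorem in~\S\ref{main}. Its proof occupies \S\S\ref{alg}--\ref{secB}, and the example is worked out in~\S\ref{eight}.

\section{$G_2$-structures and coassociative submanifolds}\label{back}

General references for this section are~\cite{HL,joyce,mclean}. Write $\RE^7=\RE^3\oplus\RE^4$, with coordinates $(t,\zeta)\in\RE\times\CX$ on the first summand and $(u,w)\in\CX^2$ on the second. For a complex coordinate $z$ put $\omega_z=\frac i2dz\we d\bar z$. The group $G_2$ is the stabilizer of
$$
\phi_0=dt\we(\omega_\zeta+\omega_u+\omega_w)+\re(d\zeta\we du\we dw).
$$
The subgroup preserving the splitting is identified with $SO(4)$ by its action on $\RE^4$. Its action on $\RE^3$ is a surjection $\lambda:SO(4)\to SO(3)$. The elements of this subgroup which fix $dt$ form the unitary group $U(2)$ of the $(u,w)$-space, and $A\in U(2)$ multiplies $\zeta$ by $(\det A)^{-1}$.

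A $G_2$-structure on a 7-manifold $M$ is a 3-form $\phi$ which is point-wise equivalent to~$\phi_0$. This is an open condition. The form determines a metric $g(\phi)$ and an orientation, and is \emph{torsion-free} if $d\phi=0$ and $d*\phi=0$. On a compact $M$, a torsion-free structure has holonomy exactly $G_2$ if and only if $\pi_1(M)$ is finite~\cite[Propn.~10.2.2]{joyce}.

Let $S$ be a complex surface with a K\"ahler form $\omega$ and a holomorphic 2-form $\Omega$ satisfying $2\omega^2=\Omega\we\bar\Omega$. Then $\RE\times S\times\CX$ has the torsion-free structure
\begin{equation}\label{prod}
\begin{split}
\phi&=dt\we(\omega+\omega_w)+\re(\Omega\we dw),\\
*\phi&=\tfrac14\Omega\we\bar\Omega+\omega\we\omega_w-dt\we\im(\Omega\we dw).
\end{split}
\end{equation}

We call a 4-dimensional submanifold $X$ \emph{coassociative} if $\phi|_X=0$. If $\phi$ is torsion-free, this means that $X$, suitably oriented, is calibrated by $*\phi$. For coassociative $X$, the map $v\mapsto(v\lrcorner\phi)|_X$ identifies normal vectors with self-dual 2-forms. If $d\phi=0$, the derivative at zero of $v\mapsto\exp_v^*\phi$ is $v\mapsto d(v\lrcorner\phi)|_X$. On a closed 4-manifold this operator has an explicit right inverse.

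\begin{lemma}\label{inv}
Let $X$ be a closed oriented Riemannian 4-manifold, let $\Delta^{-1}$ be the Green operator of its Hodge Laplacian, and put $Q_X=(1+*)\,d^*\Delta^{-1}$. Then $Q_X$ is a bounded map from $L^2_{n-1}$ 3-forms to $L^2_n$ self-dual 2-forms, depends smoothly on the metric, and satisfies $dQ_Xs=s$ for exact $s$.
\end{lemma}
\begin{proof}
If $s$ is exact then $\gamma=d^*\Delta^{-1}s$ satisfies $d\gamma=s$, and $*\gamma$ is closed. The dependence on the metric is smooth because the dimension of $\ker\Delta$ is constant.
\end{proof}

Finally we recall Joyce's equation. Let $\pi_1,\pi_7,\pi_{27}$ be the projections of 3-forms onto their irreducible components with respect to $\phi$. For small $\sigma$ define $F(\sigma)$ by
$$
*_{\phi+\sigma}(\phi+\sigma)=*\phi+*\bigl(\tfrac43\pi_1\sigma+\pi_7\sigma-\pi_{27}\sigma\bigr)-F(\sigma).
$$
Thus $F$ is a universal smooth point-wise function with $F(\sigma)=O(|\sigma|^2)$.

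\begin{thrm}[{\cite[Theorem~10.3.7]{joyce}}]\label{J}
There is a universal $\eps_1>0$ with the following property. Let $\phi$ be a closed $G_2$-structure on a compact 7-manifold, $\psi$ a 3-form with $d^*\psi=d^*\phi$, and $\eta$ a 2-form. Suppose that $|\psi|,|d\eta|\le\eps_1$ everywhere and
$$
(dd^*+d^*d)\eta=d^*\bigl(\psi+\tfrac13\langle d\eta,\phi\rangle\psi\bigr)+*dF(d\eta).
$$
Then $\phi+d\eta$ is torsion-free.
\end{thrm}

\section{From cone manifolds to the approximating fibrations}\label{approx}

Let $B$ be a closed connected oriented 3-manifold and $K\subset B$ a link. A \emph{Euclidean cone structure} on $(B,K)$ is a flat metric on $B\minus K$ which near each point of $K$ takes the form $dt^2+dr^2+\beta^2r^2d\theta^2$ in cylindrical coordinates around~$K$. The cone angle $2\pi\beta$ is constant on each component of~$K$. Put $\pi=\pi_1(B\minus K)$. The universal cover of $B\minus K$ has a developing map to $\RE^3$, and we write $h_0:\pi\to SO(3)$ for the linear part of the holonomy.

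\begin{defn}\label{adm}
Let $T=\RE^4/\Lambda$ be a flat torus and let $\rho$ be a homomorphism from $\pi$ to the orientation-preserving isometries of $T$, with linear part $\rho_0:\pi\to SO(4)$. The triple $(B,K,\rho)$ is \emph{admissible} if
\begin{enumerate}
\item[(i)] $\lambda\circ\rho_0=h_0$;
\item[(ii)] each component of $K$ has $0<\beta<1$, and its meridian acts on $T$ with a 2-dimensional fixed set.
\end{enumerate}
\end{defn}

Fix an admissible triple. For $L\ge1$, write $LB$ for $B$ with distances multiplied by~$L$. Let $M^*\to LB\minus K$ be the flat $T$-bundle defined by~$\rho$. By (i), the form $\phi_0$ descends to a flat $G_2$-structure on $M^*$ with coassociative fibres. We shall complete $M^*$ over $K$ using the following surfaces.

Suppose that $0<\beta<1$ and that $E=\CX/\Lambda_E$ is an elliptic curve whose lattice is invariant under $e^{2\pi i\beta}$. Let $\zeta$ range over the universal cover $\widetilde{\CX^*}$ of $\CX^*$, and put
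$$
S^*=(\widetilde{\CX^*}\times E)/\ZE,\qquad (\zeta,u)\sim(e^{2\pi i\beta}\zeta,\,e^{-2\pi i\beta}u),
$$
where the generator increases $\arg\zeta$ by $2\pi\beta$. This surface carries the flat forms $\omf=\omega_\zeta+\omega_u$ and $\Omega=d\zeta\we du$, and is fibred over $\CX^*$ by $c=\zeta^{1/\beta}$.

Write $E$ as $y^2=x^3+A_1x+A_2$, with $x=\wp(u)$ and $y=\frac12\wp'(u)$. Multiplying $x$ by $(c/\zeta)^2$ and $y$ by $(c/\zeta)^3$ identifies $S^*$ with the part $c\ne0$ of the Weierstrass fibration
\begin{equation}\label{weier}
y^2=x^3+A_1c^{4(1-\beta)}x+A_2c^{6(1-\beta)}.
\end{equation}
Each exponent is an integer unless its coefficient vanishes. The exponents are less than 4 and 6 respectively, so \eqref{weier} is a minimal equation and has at worst a rational double point (see~\cite{mir} for the facts on elliptic surfaces used here). Let $c:S\to\CX$ be the minimal resolution. Since $\Omega$ is a constant multiple of $dc\we dx/y$, it extends to a nowhere vanishing holomorphic form on~$S$. The possible values of $\beta$ and the Kodaira types of the central fibre $S_0$ are
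$$
\begin{array}{c|ccccccc}
\beta&5/6&3/4&2/3&1/2&1/3&1/4&1/6\\\hline
S_0&\mathrm{II}&\mathrm{III}&\mathrm{IV}&\mathrm{I}_0^*&\mathrm{IV}^*&\mathrm{III}^*&\mathrm{II}^*
\end{array}
$$
In every case $S_0$ is simply-connected, and hence so is the preimage of any disc about~$0$. In the first three cases the function $c$ has exactly one critical point.

Let $\GG$ be the compact group of automorphisms of $S^*$ of the form
$$
(\zeta,u)\mapsto(e^{i\theta}\zeta,\ \mu u+u_0),
$$
where $\theta\in\RE$, $\mu\Lambda_E=\Lambda_E$, and $u_0\in E$ is fixed by $e^{2\pi i\beta}$. The action of $\GG$ extends to~$S$. Indeed, $\theta$ and $\mu$ rescale the coordinates in~\eqref{weier}, while $u_0$ acts by translation by a torsion section, and such translations are regular on a relatively minimal elliptic surface. The real dilations of $\zeta$ extend to $S$ in the same way as the rotations.

\begin{thrm}\label{ALG}
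There is a $\GG$-invariant K\"ahler form $\omega$ on $S$ with $2\omega^2=\Omega\we\bar\Omega$ such that, outside a compact set,
$$
\omega=\omf+d\alpha,\qquad |\nabla^j\alpha|=O(e^{-\kappa_0|\zeta|})\quad\text{for all }j\ge0,
$$
where $\kappa_0>0$ and the 1-form $\alpha$ is $\GG$-invariant.
\end{thrm}

The proof is given in~\S\ref{alg}. Next we identify the ends of $M^*$. Choose $r_0>0$ so that the components of $K$ have disjoint tubular neighbourhoods of radius $r_0$ in~$B$.

\begin{lemma}\label{local}
Over the tube around a component of $K$, the manifold $M^*$ with its $G_2$-structure is isomorphic to
$$
\bigl(\RE\times(S^*\cap\{|\zeta|<Lr_0\})\times\CX\bigr)/\Pi
$$
for a suitable $E$. The group $\Pi$ acts on $S^*$ through $\GG$. It acts on $\RE\times\CX$ freely, properly discontinuously and cocompactly, and is generated by a lattice $\Pi_0$ of translations of $\CX$ and a screw motion along $\RE$. It preserves $dt$, $\omega_w$ and $\Omega\we dw$.
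\end{lemma}
\begin{proof}
As $\lambda$ is onto, we may assume that the component develops onto the $t$-axis. The fundamental group of the punctured tube is generated by a meridian $m$, which increases $\arg\zeta$ by $2\pi\beta$, and a longitude $\ell$, which translates $t$ and rotates~$\zeta$. Both $\rho_0(m)$ and $\rho_0(\ell)$ lie in $U(2)$. By~(ii), after conjugating by $SU(2)$ and moving the origin of $T$, we have $\rho(m)=\diag(e^{-2\pi i\beta},1)$. Then $\rho_0(\ell)$, which commutes with it, is diagonal too. The intersection $\Lambda_E$ of $\Lambda$ with the $u$-line contains $(1-\rho(m))\Lambda$, so it has rank two.

The fundamental group of the end of $M^*$ acts on the coordinates $(t,\zeta,u,w)$. It is generated by $\Lambda$, the linear lift of $m$, and a lift of $\ell$. Each element acts on $u$ by a map $u\mapsto\mu u+u_0$ with $\mu\Lambda_E=\Lambda_E$. Its commutator with $m$ is the translation of $(u,w)$ by $((1-e^{-2\pi i\beta})u_0,0)$. This lies in $\Lambda$, and hence in $\Lambda_E$. Therefore the subgroup generated by $\Lambda_E$ and $m$ is normal, and the quotient $\Pi$ acts on $S^*$ through~$\GG$. The group $\Pi$ is generated by $\Pi_0=\Lambda/\Lambda_E$ and $\ell$, which act on $(t,w)$ as stated. The three forms are preserved because the linear parts lie in the subgroup $U(2)\subset G_2$.
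\end{proof}

Replace $S^*$ by $S$ in each of these ends. As $\Pi$ acts freely on $\RE\times\CX$, the result is a smooth compact 7-manifold $M$. The projection extends to a map
$$
f:M\to B,
$$
which is smooth when $(t,c)$ are used as coordinates near~$K$. Dilation of $t$ and $\zeta$ shows that $M$ and $f$ are independent of $L$ up to diffeomorphism. Let $C\subset M$ be the set of critical points of~$f$. Over a component of $K$ with $\beta>1/2$, the set $C$ is a copy of the flat 3-manifold $(\RE\times\CX)/\Pi$.

\begin{prop}\label{pi1}
Let $\Lambda_0\subset\Lambda$ be the smallest $\rho_0(\pi)$-invariant subgroup containing the lattices $\Lambda_E$ of all the components of $K$. There is an exact sequence
$$
\Lambda/\Lambda_0\to\pi_1(M)\to\pi_1(B)\to1 .
$$
\end{prop}
\begin{proof}
The bundle $M^*$ gives an exact sequence $\Lambda\to\pi_1(M^*)\to\pi\to1$. Each completed end has fundamental group $\Pi$. By van Kampen's theorem, $\pi_1(M)$ is therefore the quotient of $\pi_1(M^*)$ by the normal closure of the lattices $\Lambda_E$ and the chosen lifts of the meridians.
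\end{proof}

Let $\chi_0:\RE\to[0,1]$ be smooth, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. For large $L$, define a closed $\GG$-invariant 2-form on $S$ by
$$
\omega_L=\begin{cases}\omega,&|\zeta|\le Lr_0/2,\\
\omf+d\bigl(\chi_0(|\zeta|-Lr_0/2)\,\alpha\bigr),&|\zeta|\ge Lr_0/2.\end{cases}
$$
Substitute $\omega_L$ for $\omega$ in the right-hand sides of~\eqref{prod}. The two resulting forms are closed and $\Pi$-invariant, and they equal $\phi_0$ and $*\phi_0$ for $|\zeta|\ge Lr_0/2+1$. They therefore extend to closed forms $\phi_L$ and $\Theta_L$ on~$M$.

\begin{prop}\label{appr}
For large $L$, the form $\phi_L$ is a closed $G_2$-structure which vanishes on the fibres of $f$. The injectivity radius of $g(\phi_L)$ is bounded below, and each covariant derivative of the curvature and of $\phi_L$ is bounded, independently of~$L$. The form $\psi_L=\phi_L-*\Theta_L$ satisfies
$$
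d^*\psi_L=d^*\phi_L,\qquad\|\psi_L\|_{L^2_n}\le C_ne^{-\kappa L}\quad\text{for all }n,
$$
for some $\kappa>0$.
\end{prop}
\begin{proof}
Both $dt$ and $\Omega$ restrict to zero on a fibre, and so does $\phi_L$. Outside the cut-off regions $Lr_0/2\le|\zeta|\le Lr_0/2+1$, the form $\phi_L$ is either flat or the product structure~\eqref{prod} for the fixed metric of Theorem~\ref{ALG}. There $\psi_L=0$. The cut-off regions have volume $O(L^2)$, and on them $\phi_L-\phi_0$ and $\Theta_L-*\phi_0$ are $O(e^{-\kappa_0r_0L/2})$ with all derivatives. This gives the estimates, for any $\kappa$ smaller than all the numbers $\kappa_0r_0/2$. The injectivity radius is bounded below because $\Lambda$, $\Pi_0$ and $S$ do not depend on $L$, while distances in the base grow with~$L$. The identity for $d^*\psi_L$ follows from $d\Theta_L=0$.
\end{proof}

\section{The gluing theorem for torus fibrations}\label{main}

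Distances and norms on $M$ are measured with $g(\phi_L)$. In this metric the fibres have a fixed size and the diameter of $M$ is of order~$L$.

\begin{mainthm}
Let $(B,K,\rho)$ be admissible, and let $f:M\to B$ and $C\subset M$ be as in~\S\ref{approx}. Fix $\eps>0$ and an integer $k\ge2$. For every sufficiently large $L$ there are a torsion-free $G_2$-structure $\tilde\phi_L$ on $M$ and a $C^k$ diffeomorphism $h_L$ of $M$ with the following properties.
\begin{enumerate}
\item[(i)] The form $\tilde\phi_L$ is cohomologous to $\phi_L$, and $\|\tilde\phi_L-\phi_L\|_{C^k}=O(e^{-\kappa L})$. As $L\to\infty$, the metrics $L^{-2}g(\tilde\phi_L)$ converge to the cone manifold $B$ in the Gromov--Hausdorff sense.
\item[(ii)] If $\pi_1(B)$ is finite and $\Lambda_0$ has rank four, then $g(\tilde\phi_L)$ has holonomy $G_2$.
\item[(iii)] The map $h_L$ is $O(e^{-\kappa L})$-close to the identity in $C^k$ and equals the identity near~$C$. Every fibre of $f\circ h_L^{-1}$ is calibrated by $*\tilde\phi_L$ at all of its points at distance at least $\eps$ from~$C$.
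\end{enumerate}
In particular, the fibres which stay at distance at least $\eps$ from $C$ are compact calibrated 4-tori. If all the cone angles exceed $\pi$, then $C$ is a 3-dimensional submanifold of~$M$.
\end{mainthm}

\begin{remarks}
(1) If every $\beta$ is at most $1/2$, then $B$ is an orbifold and $M$ resolves a flat 7-orbifold. The singular fibres then have multiple components, and $C$ has codimension two. It is the angles greater than $\pi$ which give the sharper form of~(iii).

(2) Here is the reason why the argument stops short of $C$. A singular fibre of type IV consists locally of three sheets meeting along a 2-torus. Each sheet has a finite-dimensional space of deformations, whereas requiring deformed sheets to meet along a surface imposes infinitely many conditions. A similar difficulty for special Lagrangian fibrations is discussed by Joyce~\cite{joyceSYZ}. We make no claim as to whether these conditions hold for $\tilde\phi_L$.
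\end{remarks}

The proof has two steps. We first correct the 3-form and then move the fibres.

\begin{thmA}
For each $k$ and all sufficiently large $L$, there is a smooth exact 3-form $\sigma_L$ on $M$ such that $\|\sigma_L\|_{C^k}=O(e^{-\kappa L})$ and $\phi_L+\sigma_L$ is torsion-free.
\end{thmA}

\begin{thmB}
Given $\eps>0$ and $k\ge2$, there are $\delta_0,C_0>0$ such that the following holds for all large $L$. Let $\sigma$ be a smooth exact 3-form on $M$ with $\delta=\|\sigma\|_{C^{2k+5}}\le\delta_0$. Then there is a $C^k$ vector field $v$ on $M$, vanishing near $C$ and satisfying $\|v\|_{C^k}\le C_0\delta$, such that $\exp_v^*(\phi_L+\sigma)$ restricts to zero on the fibres of $f$ at all points at distance at least $\eps/2$ from~$C$.
\end{thmB}

To deduce the Main Theorem, apply Theorem~A with $2k+5$ in place of $k$, put $\tilde\phi_L=\phi_L+\sigma_L$, and apply Theorem~B to $\sigma_L$. The geometry is uniformly bounded and $v$ is small in $C^1$, so $h_L=\exp_v$ is a local diffeomorphism homotopic to the identity, and hence a diffeomorphism. It moves points by less than $\eps/2$ when $L$ is large, which proves~(iii). Clause~(ii) follows from Proposition~\ref{pi1}.

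For the convergence in~(i), note that the fibres of $f$ have bounded diameter. At distance $R$ from the singular fibres, $g(\phi_L)$ differs by $O(e^{-\kappa_0R})$ from the flat metric, for which $f$ is a Riemannian submersion to~$LB$. Near the singular fibres, $g(\phi_L)$ is a product of $dt^2$ with a fixed metric. Hence $f$ distorts distances by $o(L)$.

\section{Proof of Theorem~\ref{ALG}}\label{alg}

We use the following special case of the existence theorem of Tian and Yau, in the form given by Hein.

\begin{thrm}[{\cite[Theorem~1.1]{TY}, \cite[Propn.~4.1]{heinT}}]\label{TYH}
Let $\omega_0$ be a K\"ahler form on $S$ which equals $\omf$ outside a compact set. Let $H$ be a smooth compactly supported function with $\int_S(e^H-1)\omega_0^2=0$. Then there is a smooth function $p$, bounded with all its derivatives, such that $\omega_0+\ddb p$ is a K\"ahler form uniformly equivalent to $\omega_0$ and $(\omega_0+\ddb p)^2=e^H\omega_0^2$.
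\end{thrm}

The general hypotheses of that theorem hold because $\omega_0$ is complete, has bounded geometry, and has a single flat end of quadratic volume growth.

\begin{lemma}
There is a $\GG$-invariant K\"ahler form $\omega_0$ on $S$ which equals $\omf$ outside a compact set and satisfies $\int_S(2\omega_0^2-\Omega\we\bar\Omega)=0$.
\end{lemma}
\begin{proof}
The surface $S$ is quasi-projective. By averaging and scaling, choose a $\GG$-invariant K\"ahler form $\omega_1$ whose fibres have the same area as~$E$. On each smooth fibre solve $\omega_1=\omega_u+\ddb p_1$ with $p_1$ of mean zero. This defines a smooth invariant function $p_1$ on~$S^*$. The closed form $\omega_1-\omf-\ddb p_1$ vanishes on the fibres, so it can be written as
$$
i\,(a\,d\zeta\we d\bar u+\bar a\,du\we d\bar\zeta+b\,d\zeta\we d\bar\zeta).
$$
Closedness gives $\partial a/\partial u=0$, so $a$ is constant on each fibre. Invariance under $u\mapsto-u$ then gives $a=0$. It follows that $b$ is constant on the fibres, and by invariance it depends only on $|\zeta|$. After solving an ordinary differential equation we obtain $\omega_1=\omf+\ddb p_2$ on $S^*$, with $p_2$ invariant.

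The form $\omega_1-\ddb\bigl((1-\chi_0(|\zeta|-1))p_2\bigr)$ equals $\omega_1$ for $|\zeta|\le1$ and $\omf$ for $|\zeta|\ge2$. On each fibre in between it is a convex combination of two area forms. It therefore becomes K\"ahler when we add $b_1(|\zeta|)\omega_\zeta$, where $b_1\ge0$ has compact support in $(0,\infty)$ and is large on $[1,2]$. Finally, add $b_2(|\zeta|)\omega_\zeta$ with $b_2$ compactly supported in the flat region. This changes the integral in the statement by $4\int b_2\,\omega_\zeta\we\omega_u$. That number can take any value with $|b_2|\le1/2$, since the end has infinite volume.
\end{proof}

Apply Theorem~\ref{TYH} with $2e^H\omega_0^2=\Omega\we\bar\Omega$, and put $\omega=\omega_0+\ddb p$. If $p'$ is another such solution, with K\"ahler form $\omega'$, then $\ddb(p-p')\we(\omega+\omega')=0$. So $p-p'$ is a bounded harmonic function for the complete K\"ahler metric $\omega+\omega'$. This metric has quadratic volume growth, and hence $p-p'$ is constant~\cite{CY}. Taking $p'$ to be a translate of $p$ by an element of $\GG$, and comparing suprema, we see that $p$ is $\GG$-invariant.

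It remains to prove the decay. On the end, $p$ is bounded and harmonic for $\omega_0+\omega$. Integration by parts against cut-off functions, whose energies can be kept bounded because of the quadratic volume growth, gives $\nabla p\in L^2$. Interior elliptic estimates then show that $\nabla^jp$ lies in $L^2$ and tends to zero at infinity, for every $j\ge1$.

On the end write $p=p^0+p^\perp$, where $p^0$ is the average over the fibres. The Monge--Amp\`ere equation there reads
\begin{equation}\label{MA}
p_{\zeta\bar\zeta}+p_{u\bar u}=2\bigl(|p^\perp_{\zeta\bar u}|^2-p_{\zeta\bar\zeta}\,p^\perp_{u\bar u}\bigr).
\end{equation}
The right-hand side is $o(1)|\nabla^2p^\perp|$ as $|\zeta|\to\infty$. Let $y$ be an $L^2_2$ function supported in the end, with mean zero on each fibre. The Poincar\'e inequality on $E$ and two integrations by parts give $\|y\|_{L^2_2}\le C'\|\Delta y\|_{L^2}$. Apply this to $y=(1-\chi_0(|\zeta|-r))p^\perp$, and put $e(r)=\|p^\perp\|^2_{L^2_2(|\zeta|\ge r)}$. Since $\Delta$ commutes with averaging, \eqref{MA} yields
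$$
e(r+1)\le o(1)\,e(r)+C''\bigl(e(r)-e(r+1)\bigr).
$$
Thus $e(r+1)\le\vartheta e(r)$ for some $\vartheta<1$ and all large $r$. All derivatives of $p^\perp$ are bounded, so by interpolation they are all $O(e^{-\kappa_0|\zeta|})$ for some $\kappa_0>0$.

Averaging \eqref{MA} now shows that $\ddb p^0=b(|\zeta|)\omega_\zeta$, where $b$ and its derivatives decay exponentially. The form
$$
\alpha=\re(i\bar\partial p^\perp)-\Bigl(\int_{|\zeta|}^\infty b(s)\,s\,ds\Bigr)d\arg\zeta
$$
has the required properties. \qed

\section{Removing the torsion}\label{secA}

We prove Theorem~A. The constants in this section are independent of $L$, by the bounds on the geometry in Proposition~\ref{appr}. Let $P$ be the $L^2$-orthogonal projection from the 3-forms on $M$ onto the exact ones. Then
$$
dPs=0,\qquad d^*Ps=d^*s,\qquad\|Ps\|_{L^2}\le\|s\|_{L^2}.
$$
The elliptic estimate for $d+d^*$ therefore gives $\|Ps\|_{L^2_n}\le C_n\|s\|_{L^2_n}$ for every~$n$. No lower bound on the eigenvalues of the Laplacian is needed.

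Fix $n\ge k+5$. Then $L^2_n$ is a Banach algebra which embeds in $C^{k+1}$, with uniform constants. For exact $\sigma$, small in $L^2_n$, put
$$
\mathcal{T}(\sigma)=P\bigl(\psi_L+\tfrac13\langle\sigma,\phi_L\rangle\psi_L-*F(\sigma)\bigr).
$$
In the $L^2_n$ norm we have
$$
\|\mathcal{T}(0)\|\le C'\|\psi_L\|,\qquad
\|\mathcal{T}(\sigma)-\mathcal{T}(\sigma')\|\le C'\bigl(\|\psi_L\|+\|\sigma\|+\|\sigma'\|\bigr)\|\sigma-\sigma'\|.
$$
For large $L$, the map $\mathcal{T}$ is thus a contraction of the ball of radius $2C'\|\psi_L\|=O(e^{-\kappa L})$. Let $\sigma_L$ be its fixed point. As $d^*=-*d\,*$ on 3-forms,
$$
d\sigma_L=0,\qquad
d^*\sigma_L=d^*\bigl(\psi_L+\tfrac13\langle\sigma_L,\phi_L\rangle\psi_L\bigr)+*dF(\sigma_L).
$$
This is a quasilinear system whose symbol is close to that of $d+d^*$ and so is injective. Hence $\sigma_L$ is smooth. Write $\sigma_L=d\eta$ with $d^*\eta=0$. Then $\eta$ satisfies the hypotheses of Theorem~\ref{J}, and $\phi_L+\sigma_L$ is torsion-free. \qed

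\section{Perturbing the fibres}\label{secB}

We prove Theorem~B. Put $X_b=f^{-1}(b)$ and $n=k+3$, so that $L^2_n\subset C^k$ and $L^2_{n-1}$ is an algebra in dimension four. Away from $C$ we identify normal vectors to $X_b$ with self-dual forms, using $\phi_L$. The idea is to invert the linearized operator only on the part of each fibre which lies away from~$C$. These parts form a smooth family even where the fibres degenerate.

\emph{Truncated fibres.} For each component of $K$ choose a smooth $\GG$-invariant function $r:S\to[0,1]$ which vanishes near the critical points of $c$ and equals $1$ at distance at least $\eps/4$ from them. Choose a regular value $a\in(0,1)$ of the restriction of $r$ to the smooth surface $S_0\cap\{r>0\}$. By Ehresmann's theorem there is $c_0>0$ such that the sets
$$
Y_b=X_b\cap\{r\ge a\},\qquad b=(t,c),\quad|c|\le c_0,
$$
form a smooth bundle of compact 4-manifolds with boundary. Let $\chi$ be a smooth function of $r$ which vanishes near $[0,a]$ and equals $1$ near $r=1$. For any $b\in B$, let $X'_b$ be the set of points of $X_b$ at distance at least $\eps/2$ from~$C$. When $|c|\le c_0$, we have $\chi=1$ near $X'_b$.

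Put $Z_b=Y_b$ if $b$ lies in one of the tubes $|c|<c_0/4$, and $Z_b=X_b$ otherwise.

\begin{lemma}\label{Q}
There are linear maps $Q_b$ from $L^2_{n-1}$ 3-forms on $Z_b$ to $L^2_n$ self-dual forms on $Z_b$ such that
\begin{equation}\label{rightinv}
dQ_bs=s\quad\text{on }X'_b,\qquad\text{whenever $s$ is exact on }Z_b.
\end{equation}
For $|c|<c_0/2$, the form $Q_bs$ depends only on $s|_{Y_b}$ and is supported in the support of~$\chi$. In local trivializations of the bundles of manifolds $X_b$ and $Y_b$, the operators $Q_b$ depend smoothly on $b$. They and their derivatives in $b\in LB$ are bounded independently of $b$ and~$L$.
\end{lemma}
\begin{proof}
Over the set where $|c|\le c_0$ and $t$ lies in a unit interval, identify the $Y_b$ with a fixed manifold~$Y$. The operator $d:L^2_n\to L^2_{n-1}$ on the 2-forms of $Y$ has closed range, by Hodge theory with boundary~\cite{sch}. So there is a bounded operator $I$ on 3-forms with $dIs=s$ for exact~$s$. Let $\hat Y$ be the double of $Y$. Give it metrics, depending smoothly on $b$, which agree with the metric of $Y_b$ near the support of~$\chi$. Using Lemma~\ref{inv}, put
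$$
Q'_bs=\chi\,Q_{\hat Y}\,d(\chi Is),
$$
where $\chi Is$ is extended by zero to $\hat Y$. For exact $s$ we have $dQ'_bs=s$ in the interior of $\{\chi=1\}$. Thus $Q'_b$ satisfies~\eqref{rightinv}. When $c\ne0$ we may also regard it as an operator on $X_b$, by restriction and extension by zero.

Outside the tubes $|c|\le c_0/2$, the operator $Q_{X_b}$ of Lemma~\ref{inv} satisfies~\eqref{rightinv}. This property is preserved by convex combinations. So we define $Q_b$ by patching the operators $Q'_b$ and $Q_{X_b}$ with a partition of unity on $LB$ which has bounded multiplicity and bounded derivatives.

The operators $Q'_b$ come from finitely many fixed local models, which are invariant under translation of $t$ and independent of~$L$. Outside the tubes $|c|<c_0/4$, each point of $LB$ has a neighbourhood of definite size over which $f$ can be trivialized so that $\phi_L$ lies in a fixed $C^\infty$-compact set of $G_2$-structures. This follows from the convergence to the flat structure in Theorem~\ref{ALG}. The bounds are therefore uniform.
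\end{proof}

\emph{The non-linear equation.} For a small $L^2_n$ normal field $v$ on $Z_b$, define $N_b(v)$ by
\begin{equation}\label{expand}
\exp_v^*(\phi_L+\sigma)=\sigma|_{Z_b}+d(v\lrcorner\phi_L)|_{Z_b}+N_b(v).
\end{equation}
The map $\exp_v:Z_b\to M$ is homotopic to the inclusion, $\phi_L$ vanishes on $Z_b$, and $\sigma$ is exact. So the left-hand side is exact, and hence so is $\sigma|_{Z_b}+N_b(v)$.

In local coordinates the left-hand side of \eqref{expand} is a cubic polynomial in the first derivatives of $v$. Its coefficients are uniformly bounded $C^{2k+5}$ functions of $b$, of the point of $Z_b$, and of~$v$. Consequently $(b,v)\mapsto N_b(v)\in L^2_{n-1}$ is of class $C^{k+1}$, with uniform bounds. Moreover $N_b(0)=0$, and the derivative of $N_b$ at zero is $v\mapsto d(v\lrcorner\sigma)|_{Z_b}$. Hence
$$
\|N_b(v)-N_b(v')\|_{L^2_{n-1}}\le C'\bigl(\delta+\|v\|_{L^2_n}+\|v'\|_{L^2_n}\bigr)\|v-v'\|_{L^2_n}.
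$$
If $\delta_0$ is small enough, the contraction principle shows that the equation
\begin{equation}\label{fix}
v=-Q_b\bigl(\sigma|_{Z_b}+N_b(v)\bigr)
\end{equation}
has a unique solution $v_b$ in a small ball of fixed radius, and that $\|v_b\|_{L^2_n}=O(\delta)$. By \eqref{rightinv} and \eqref{expand}, the form $\exp_{v_b}^*(\phi_L+\sigma)$ vanishes on~$X'_b$.

For $|c|<c_0/2$, the solution is supported in the support of $\chi$, and equation \eqref{fix} involves only~$Y_b$. We extend $v_b$ by zero to $X_b$ where necessary. In particular, the problems on $X_b$ and on $Y_b$ have the same solution for $|c|$ near $c_0/4$, so the change in the definition of $Z_b$ there causes no discontinuity.

By the implicit function theorem, $b\mapsto v_b\in L^2_n$ is of class $C^k$. At fixed $v$, the derivatives in $b$ of the right-hand side of \eqref{fix}, up to order $k$, are $O(\delta+\|v\|_{L^2_n})$. Differentiating \eqref{fix} repeatedly, we find that the derivatives of $v_b$ up to order $k$ are $O(\delta)$ in $L^2_n$. Since $L^2_n\subset C^k$, the fields $v_b$ together form a $C^k$ vector field $v$ on $M$ with $\|v\|_{C^k}\le C_0\delta$. It vanishes on the neighbourhood $\{|c|<c_0/2,\ r<a\}$ of~$C$. This proves Theorem~B and completes the proof of the Main Theorem. \qed

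\section{The figure-eight knot}\label{eight}

Let $K_0\subset S^3$ be the figure-eight knot. Its group has the presentation
$$
\pi_0=\langle a,b\mid ag=gb\rangle,\qquad g=ba^{-1}b^{-1}a,
$$
where $a$ and $b$ are meridians. Let $\nu:\pi_0\to\ZE$ send both of them to~$1$. The pair $(S^3,K_0)$ has a Euclidean cone structure with angle $2\pi/3$. It is the orbifold $\RE^3/\Gamma$, where $\Gamma$ is the crystallographic group $P2_13$, whose point group is the tetrahedral group~\cite{dun}.

Identify $\RE^4$ with the quaternions $\HH$ so that $\lambda$ sends left multiplication by a unit quaternion to the corresponding rotation of $\RE^3$ and kills right multiplications. Since $H^2(S^3\minus K_0;\ZE_2)=0$, the linear holonomy lifts to a homomorphism $\tilde h$ from $\pi_0$ to the unit quaternions. Multiplying by $(-1)^\nu$ if necessary, we may assume that $q=\tilde h(a)$ has order three. After a conjugation, $q=\frac12(-1+\mathbf i+\mathbf j+\mathbf k)$, and the image of $\tilde h$ is the binary tetrahedral group~$G$. This is the group of units of the Hurwitz order $\Lambda=\ZE\langle1,\mathbf i,\mathbf j,q\rangle$. Define a linear action on $T=\HH/\Lambda$ by
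$$
\rho(\gamma)x=\tilde h(\gamma)\,x\,q^{\nu(\gamma)}.
$$
The reduction of $\nu$ modulo 3 factors through $G$. So $\rho$ also factors through $G$, and its image contains the left multiplications by $\pm1,\pm\mathbf i,\pm\mathbf j,\pm\mathbf k$.

The meridian $a$ acts by $x\mapsto qxq$. This is a rotation of order three of the plane spanned by $1$ and $q$, and it fixes the orthogonal plane. Pulling back gives the following.

\begin{prop}
Let $B\to S^3$ be any finite connected cover branched along $K_0$ with all branching indices at most~$3$. Let $K$ be the union of the components over $K_0$ of index $1$ or~$2$. With the pulled-back cone structure and representation, $(B,K,\rho)$ is admissible. The singular fibres are of type $\mathrm{IV}^*$ over the components of index $1$ and of type $\mathrm{IV}$ over those of index~$2$.
\end{prop}
\begin{proof}
Along a component of index $j$, the cone angle is $2\pi j/3$ and the monodromy is conjugate to $\rho(a)^j$. For $j=3$, both the flat metric and the flat bundle extend across the component. For $j=1,2$, condition (ii) of Definition~\ref{adm} holds. Condition (i) holds by the choice of~$\tilde h$.
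\end{proof}

The double branched cover is the lens space $L(5,2)$, and $K$ is then a knot~\cite{rol}.

\begin{thrm}\label{ex}
The manifold $M$ associated with the double branched cover has
$$
\pi_1(M)\cong\ZE_5,\qquad b^2(M)=1,\qquad b^3(M)=2.
$$
The metrics given by the Main Theorem have holonomy $G_2$, and the critical set $C$ is a connected flat 3-manifold. The conclusions of the Main Theorem also hold for the universal cover of $M$, which is fibred over $S^3$.
\end{thrm}
\begin{proof}
\emph{The fundamental group.} As $G$ has no subgroup of index two, the monodromy group over $B\minus K$ is still $G$. The lattice $\Lambda_E$ is spanned by $1$ and $q$. So $\Lambda_0$ contains $1,\mathbf i,\mathbf j,q$ and equals~$\Lambda$. Proposition~\ref{pi1} gives $\pi_1(M)\cong\pi_1(B)\cong\ZE_5$. All the claims now follow except those on the Betti numbers. We compute these from the Leray spectral sequence of $f$ with real coefficients.

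\emph{The direct images.} Let $V$ be the local system with fibre $H^1(T)$, and let $\iota$ denote the inclusion of a knot complement. We claim that $R^sf_*\RE=\iota_*\Lambda^sV$.

The lattice fixed by $\rho(a)$ is spanned by $\mathbf i-\mathbf j$ and $\mathbf j-\mathbf k$ and has covolume $\sqrt3$. The covolumes of $\Lambda_E$ and $\Lambda$ are $\sqrt3/2$ and $1/2$. So the sum of the two plane lattices has index three in $\Lambda$, and $\Pi_0$ acts on $S$ through a group of translations of order three. In the model $y^2=x^3+A_2c^2$, the two non-zero torsion sections are $x=0$, $y=\pm\sqrt{A_2}\,c$. They meet the two exceptional curves of $S$, one each. Hence $\Pi_0$ permutes the three components of $S_0$ cyclically.

The cohomology of a singular fibre $(S_0\times\CX)/\Pi_0$ is therefore $H^*(S^2)\otimes H^*(T^2)$. Specialization maps it isomorphically onto $(H^0(E)\oplus H^2(E))\otimes H^*(T^2)$, which is the part of $H^*(T)$ fixed by the meridian. This proves the claim.

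\emph{Reduction to $S^3$.} Regard $W=\Lambda^sV$ as a local system on $S^3\minus K_0$, and put $W^-=W\otimes(-1)^\nu$. Then
$$
H^r(B;\iota_*W)=H^r(S^3;\iota_*W)\oplus H^r(S^3;\iota_*W^-).
$$
The kernel of $\Gamma\to G$ is a lattice of translations, so $S^3$ is the quotient of a flat 3-torus by~$G$. The first summand is thus $(\Lambda^r\RE^3\otimes W)^G$.

We show that the second summand vanishes. The meridian has no eigenvalue $1$ on $W^-$, so this summand equals $H^r(S^3\minus K_0;W^-)$, and it is zero for $r=0$. The knot complement is homotopy equivalent to a 2-complex with Euler characteristic zero, so it suffices to treat $r=1$. Every 1-cocycle on $\pi_0$ is cohomologous to a cocycle $z$ with $z(a)=0$. Put $a'=bab^{-1}$. Then $g=a'^{-1}a$ and $z(g)=(1-a'^{-1})z(b)$, and the relation $ag=gb$ gives
$$
Dz(b)=0,\qquad D=a+a'^{-1}-1-aa'^{-1}-a'^{-1}a.
$$
It is enough to check that $D$ is invertible.

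The complexification of $W^-$ is a sum of representations $U\otimes\tau^\nu$, where $U$ is a representation of $G$ and $\tau\in\CX^*$. With $\xi=e^{2\pi i/3}$, the pairs $(U,\tau)$ which occur are
$$
(\CX,-1),\qquad(\CX,-\xi^{\pm1}),\qquad(\CX^2,-\xi^{\pm1}),\qquad(\CX^3,-1).
$$
Here $\CX^2$ is the standard representation and $\CX^3$ the tetrahedral one. The element $\tilde h(a')$ is conjugate to $q$ in $G$ and is different from it. Conjugating by a power of $q$, we may assume that $\tilde h(a')=\mathbf iq\mathbf i^{-1}$. Put $\tau_\pm=\frac12(\tau\pm\tau^{-1})$.

For $U=\CX$ we get $D=2\tau_+-3$. For $U=\CX^2$ we get
$$
D=(\tau_++1)(-1+\mathbf j+\mathbf k)+\tau_-\mathbf i,\qquad
\det D=3(\tau_++1)^2+\tau_-^2=2(\tau_++1)(2\tau_++1).
$$
For $U=\CX^3$, with the basis suitably ordered, we get
$$
D=\begin{pmatrix}1&-\tau^{-1}&\tau\\ \tau&-1&\tau^{-1}\\-\tau^{-1}&\tau&-1\end{pmatrix},\qquad
\det D=\tau^3-2+\tau^{-3}.
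$$
In the four cases listed above the determinants are $-5$, $-2$, $6$ and $-4$ respectively. So $D$ is invertible.

\emph{The spectral sequence.} We have shown that $E_2^{r,s}=(\Lambda^r\RE^3\otimes\Lambda^s\RE^4)^G$. This vanishes for odd $s$, because $-1\in G$ acts trivially on $\RE^3$ and by $-1$ on $\RE^4$. The representation $\RE^3$ is absolutely irreducible. The representation $\Lambda^2\RE^4$ is the sum of $\RE^3$, a trivial line, and a plane on which $G$ acts by rotations of order three. Hence the only non-zero terms of total degree 2 or 3 are $E_2^{0,2}$, $E_2^{1,2}$ and $E_2^{3,0}$, each of dimension one, and there are none of total degree~1.

The only differential which could affect these terms is $d_3:E_3^{0,2}\to E_3^{3,0}$. The closed form $\Theta_L$ has positive integral over a smooth fibre, so the fibre is not null-homologous. Its Poincar\'e dual is the pull-back of the generator of $H^3(B)$, which is therefore non-zero. Thus $d_3=0$, and $b^2(M)=1$, $b^3(M)=2$.
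\end{proof}

\end{document}
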